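\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\title{Families of Littlewood--Paley projections\\ which satisfy a maximal inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

For $j\in\Z$ let $\Delta_j$ be the Fourier projection on $\R$ onto the frequencies $2^j<|\xi|\le 2^{j+1}$. A countable family $\cF$ of subsets of $\Z$ gives rise to the maximal operator
$$M_\cF f=\sup_{A\in\cF}\Big|\sum_{j\in A}\Delta_jf\Big|.$$
The individual projections are uniformly bounded on $L^p$, where always $1<p<\infty$. We determine the families for which $M_\cF$ is bounded, and we find its norm up to constants.

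A {\it tree of depth} $D$ assigns an integer $j(u)$ to every word $u$ of length less than $D$ in the letters $+,-$, in such a way that $j(u)<j(u+)$ and $j(u)<j(u-)$. Write $\theta|i$ for the first $i$ letters of a word $\theta$. The family $\cF$ {\it shatters} the tree if for every $\theta\in\{+,-\}^D$ there is $A\in\cF$ with
\begin{equation}\label{sets}
j(\theta|i)\in A\iff\theta_{i+1}=+,\qquad 0\le i<D.
\end{equation}
Let $d(\cF)$ be the supremum of the depths of the shattered trees. This is Littlestone's dimension [L], modified by the requirement that the labels increase along the branches.

\begin{theor}
For a family $\cF$ containing a nonempty set the following are equivalent.

(i) $M_\cF$ is bounded on $L^p(\R)$ for some $p$.

(ii) $M_\cF$ is bounded on $L^p(\R)$ for every $p$.

(iii) $d(\cF)<\infty$.

\noindent Moreover, with constants depending only on $p$,
$$c_p\sqrt{1+d(\cF)}\le\|M_\cF\|_{L^p\to L^p}\le C_p\sqrt{1+d(\cF)}.$$
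\end{theor}

The method also applies to general Mikhlin--H\"ormander multipliers. Let $\cM$ be a countable family of symbols $m:\R^n\setminus\{0\}\to[0,1]$ with
\begin{equation}\label{mikhlin}
|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}\quad\text{for all $\alpha$ and all }m\in\cM,
\end{equation}
and let $M_\cM f=\sup_{m\in\cM}|(m\hat f)^\vee|$. (Complex symbols reduce to this case by taking real and imaginary parts and making an affine change of the values.) Let $d(\cM,\e)$ be the supremum of the depths of the trees which, for some $\xi\neq0$, are shattered with margin $\e$ by the sequences $(m(2^j\xi))_{j\in\Z}$, $m\in\cM$. Margins are defined in Section 2.

\begin{theor}
Suppose that $\cM$ satisfies \eqref{mikhlin}.

(i) If $d(\cM,\e)\le C\e^{-q}$ for some $q<2$ and all $0<\e<1$, then $M_\cM$ is bounded on every $L^p(\R^n)$.

(ii) If $M_\cM$ is bounded on some $L^p(\R^n)$, then $d(\cM,\e)\le C\e^{-2}\log(2/\e)$ for $0<\e<1$.
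\end{theor}

Theorem 2 identifies the critical exponent, but unlike Theorem 1 it is not a characterization. We show in Section 5 that at $q=2$ the order of growth of $d(\cM,\e)$ does not decide boundedness. In Section 6 we use Theorem 1 to describe all rearrangements of the Littlewood--Paley series which preserve almost everywhere convergence. Multi-parameter decompositions are not treated here.

The question of which multipliers have a bounded maximal operator was first studied for the dilates of a single symbol, see Dappa and Trebels [D-T]. Christ, Grafakos, Honz\'\i k and Seeger [C-G-H-S] showed that \eqref{mikhlin} is not sufficient, and gave sufficient conditions in terms of decay of the symbol. Grafakos, Honz\'\i k and Seeger [G-H-S] improved these conditions and proved the bound $C\sqrt{\log(N+1)}$ for $N$ symbols, which is optimal for the worst family of that size. Recently Kamont, Karagulyan and Lacey [K-K-L] showed that the norm of $M_\cF$ is comparable to that of its Haar analogue, and found the worst case growth in any number of parameters. To our knowledge, no necessary and sufficient condition on an individual family was known. Since $d(\cF)\le\log_2\#\cF$, Theorem 1 contains the logarithmic bound for projections.

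The upper estimates use ideas from online learning. Trees with margins are due to Rakhlin, Sridharan and Tewari [R-S-T]. Lemma 1 builds on Littlestone's algorithm [L], on the experts of Ben-David, P\'al and Shalev-Shwartz [B-P-S], and above all on their randomization by Alon, Ben-Eliezer, Dagan, Moran, Naor and Yogev [A-Y]. These authors used it in a chaining argument to bound sequential Rademacher averages of length $N$ by $C\sqrt{dN}$. Block, Dagan and Rakhlin [B-D-R] extended their method to real valued classes. For an $L^p$ inequality we need a version which respects the order of $\Z$, allows arbitrary predictable weights and does not depend on the length.

\section{The combinatorial condition}

Let $\La$ be a countable family of sequences $\la:\Z\to[0,1]$. We say that $\La$ shatters a tree of depth $D$ {\it with margin} $\e>0$ if there are real numbers $s(u)$ such that for every $\theta\in\{+,-\}^D$ some $\la\in\La$ satisfies
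\begin{equation}\label{margin}
\theta_{i+1}\big(\la_{j(\theta|i)}-s(\theta|i)\big)\ge\e,\qquad 0\le i<D.
\end{equation}
Let $d(\La,\e)$ be the supremum of these depths. For the indicator functions of a family $\cF$ it equals $d(\cF)$ when $\e\le1/2$, and $0$ when $\e>1/2$. In Theorem 2,
$$d(\cM,\e)=\sup_{\xi\ne0}d(\La^\xi,\e),\qquad \La^\xi=\{(m(2^j\xi))_j:m\in\cM\}.$$

Let $E_j$ be the conditional expectation onto the dyadic cubes of generation $j$ in $\R^n$, that is, of side $2^{-j}$. Put $D_j=E_j-E_{j-1}$. For any bounded countable family $\La$ of real sequences let
$$H_\La f=\sup_{\la\in\La}\Big|\sum_j\la_jD_jf\Big|.$$
When $n=1$ we define $M_\La$ in the same way, with $\Delta_j$ in place of $D_j$. We write $\|H_\La\|$ and $\|M_\La\|$ for the norms on $L^p$. By dilation, they do not change if all the sequences are shifted by the same integer. In upper estimates we may assume, by density and monotone convergence, that the family is finite and that only finitely many $j$ contribute.

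The necessity of our condition is easiest to see for martingales. The test function below is of the kind used in the theorems of Ul'yanov and Olevskii on divergent rearrangements of Haar series, see [K-S].

\begin{prop}
For $n=1$ and every $\e>0$ we have $\|H_\La\|\ge c_p\,\e\sqrt{d(\La,\e)}$.
\end{prop}

\begin{proof}
Take a tree of depth $D$ satisfying \eqref{margin}, and a dyadic interval $I$ whose generation is less than the label of the root. Let $r_j$ be the Rademacher function with $D_jr_j=r_j$. For $x\in I$ define a branch $\theta(x)$ recursively, and a function $f$, by
\begin{equation}\label{test}
\theta_{i+1}(x)=r_{j(\theta(x)|i)}(x),\qquad f=1_I\sum_{i=1}^D\theta_i.
\end{equation}
Since the labels increase, the set $\{\theta|i=u\}$ is a union of intervals of generation $j(u)-1$. Hence the $\theta_i$ are independent symmetric signs on $I$, and $\|f\|_p\le C_p\sqrt D\,|I|^{1/p}$. For the same reason, on $I$,
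$$\sum_j\la_jD_jf=\sum_{i<D}\theta_{i+1}\la_{j(\theta|i)}.$$
By \eqref{margin},
$$H_\La f\ge\e D+\sum_{i<D}\theta_{i+1}s(\theta|i)\quad\text{on }I.$$
The last sum has mean zero, so $\|H_\La f\|_p\ge\e D|I|^{1/p}$.
\end{proof}

For the converse we approximate the members of $\La$ by random predictable sequences. Fix a finite interval $J\subset\Z$. A {\it predictor} consists of a probability space $(\Omega,P)$ and a rule which, given $\omega\in\Omega$ and weights $a_j\ge0$, $j\in J$, produces real numbers $v_j$, $j\in J$. We require that $v_j$ depends only on $\omega$ and on the $a_i$ with $i\le j$.

The predictor has {\it error} $\eta$ and {\it cost} $R$ for $\La$ if, whenever $\sum a_j^2\le1$ and $\la\in\La$, there is a probability measure $Q$ on $\Omega$ with
\begin{equation}\label{pred}
Q\le e^RP,\qquad \E_Q\sum_ja_j^2(v_j-\la_j)^2\le\eta^2.
\end{equation}
The measure $Q$ may depend on $\la$ and on all the weights. None of our bounds will depend on $J$.

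\section{Families inducing bounded maximal martingale transforms}

We first construct predictors whose cost is controlled by the depths of shattered trees. We then combine predictors of decreasing error to bound $H_\La$. Throughout, $\rho=2/3$.

\begin{lemma}
Let $\La$ be a family of sequences with values in $[0,1]$, and suppose that $d_l=d(\La,\rho^l/6)$ is finite for every $l\ge0$. For every $k\ge1$ there is a predictor with error $2\rho^k$ and cost
$$R_k=3\sum_{l=0}^{k-1}(k-l)d_l.$$
\end{lemma}

\begin{proof}
For $V\subset\La$ let $d_l(V,j)$ be the largest depth of a tree, with all labels at least $j$, which $V$ shatters with margin $\rho^l/6$. Put $d_l(\emptyset,j)=-1$. This number does not increase when $j$ grows or $V$ shrinks.

The predictor keeps subfamilies $V_0,\dots,V_{k-1}$, all initially equal to $\La$. It treats the indices $j\in J$ in increasing order. For each $j$ it constructs closed intervals
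$$[0,1]=I_0\supset I_1\supset\dots\supset I_k,\qquad |I_l|=\rho^l,$$
and takes for $v_j$ the midpoint of $I_k$. The passage from $I_l$ to $I_{l+1}$ has three steps.

{\it Step 1.} Let $s$ be the midpoint of $I_l$, and put
$$V^\pm=\{\mu\in V_l:\ \pm(\mu_j-s)\ge\rho^l/6\}.$$
Choose the sign $\sigma$ which minimizes $d_l(V^\sigma,j+1)$, taking $+$ in case of a tie. If $V_l\ne\emptyset$, then
\begin{equation}\label{drop}
d_l(V^\sigma,j+1)<d_l(V_l,j).
\end{equation}
Otherwise $V^+$ and $V^-$ would each shatter a tree of depth $d_l(V_l,j)$ with labels greater than $j$. Joining these at a root labelled $j$ would give a deeper tree shattered by $V_l$.

{\it Step 2.} Colour the pair $(j,l)$ red with probability $d_la_j^2/(1+d_la_j^2)$, and green otherwise. This is done with independent uniform variables, one for each pair, which make up $\omega$.

{\it Step 3.} If the pair is green, let $I_{l+1}$ be the subinterval of length $\rho^{l+1}$ at the end of $I_l$ in direction $-\sigma$, and keep $V_l$. If it is red, take the subinterval at the end in direction $\sigma$, and replace $V_l$ by $V^\sigma$.

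This defines the predictor. Now fix $\la\in\La$ and weights with $\sum a_j^2\le1$. Call $(j,l)$ {\it critical} if $\la\in V^\sigma$ in Step 1. Whether this happens is determined by the colours of the earlier pairs. Put
$$\delta_l=\rho^{3(k-l)},\qquad \kappa_l=d_l/\delta_l.$$
We define $Q$ by changing the law of the colours, so that its density is a function of the colours. Under $Q$ a pair which is not critical is always green, and a critical pair is red with probability $\kappa_la_j^2/(1+\kappa_la_j^2)$.

Under $Q$ the sequence $\la$ never leaves any $V_l$. By \eqref{drop} there are therefore at most $d_l$ red pairs with second coordinate $l$. If $d_l=0$, there are no critical pairs with second coordinate $l$ either.

A green pair contributes to $dQ/dP$ a factor at most $1+d_la_j^2$, and a red pair a factor at most $\delta_l^{-1}(1+d_la_j^2)$. Since $3\log(3/2)<2$,
$$\frac{dQ}{dP}\le\prod_{l<k}(e/\delta_l)^{d_l}\le e^{R_k}.$$

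It remains to estimate the error. For a critical pair the $Q$-probability of red is $\kappa_la_j^2$ times that of green. So if $d_l>0$,
\begin{equation}\label{green}
\E_Q\sum_{j:\ (j,l)\text{ critical and green}}a_j^2
=\kappa_l^{-1}\,\E_Q\#\{j:(j,l)\text{ red}\}\le\delta_l.
\end{equation}
Suppose that $\la_j\in I_l$. If $(j,l)$ is not critical, it is green and $\sigma(\la_j-s)<\rho^l/6$, so $\la_j\in I_{l+1}$. If it is critical and red, then again $\la_j\in I_{l+1}$. Hence $|v_j-\la_j|\le\rho^l$, where $l$ is the first index for which $(j,l)$ is critical and green, and $l=k$ if there is none. By \eqref{green},
$$\E_Q\sum_ja_j^2(v_j-\la_j)^2\le\rho^{2k}+\sum_{l<k}\rho^{2l}\delta_l\le3\rho^{2k}.$$
This proves \eqref{pred}.
\end{proof}

\begin{prop}
Let $\eta_0\ge\eta_1\ge\dots$ be positive numbers tending to $0$. Let $\La$ be a family of sequences with values in $[-\eta_0,\eta_0]$ which, for every $J$ and every $k\ge1$, has a predictor with error $\eta_k$ and cost $R_k$. Put $R_0=0$. Then
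$$\|H_\La\|\le C_{p,n}B,\qquad B=\sum_{k\ge1}\eta_{k-1}\sqrt{R_{k-1}+R_k+k}.$$
\end{prop}

\begin{proof}
We begin with a local estimate. Let $U$ be a dyadic cube. Let $g_j$, $j\in J$, be real martingale differences on $U$ with $|g_j|\le a_j$, where $a_j$ is constant on cubes of generation $j-1$ and $\sum a_j^2\le1$. We claim that there is a function $Y_U\ge0$ on $U$ with
\begin{equation}\label{local}
\sup_{\la\in\La}\Big|\sum_j\la_jg_j\Big|\le B(4+Y_U),\qquad
|\{Y_U>y\}|\le e^{-y}|U|\quad(y\ge0).
\end{equation}

Run the predictors independently on the weights $a_j(x)$. Call their outputs $v^k_j$, and put $v^0_j=0$. The zero predictor has error $\eta_0$ and cost $0$. Fix $k\ge1$ and write
$$w_j=v_j^k-v_j^{k-1},\qquad X=\sum_jw_jg_j,\qquad W=\sum_jw_j^2a_j^2,$$
$$T=R_{k-1}+R_k+k,\qquad\beta=\sqrt T/\eta_{k-1}.$$
For fixed $\omega$ the function $w_j$ is constant on cubes of generation $j-1$. Hoeffding's lemma gives
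$$E_{j-1}\exp(\pm\beta w_jg_j)\le\exp(\beta^2w_j^2a_j^2/2).$$
Iterating this and using Fubini's theorem, we see that
$$Z_k(x)=\E_P\big[\cosh(\beta X)\,e^{-\beta^2W/2}\big]$$
has mean at most $1$ over $U$. Put $Y_U=\sup_k(\log Z_k-k)^+$. The second inequality in \eqref{local} follows from Markov's inequality.

Now fix $x$ and $\la$. Let $Q_k$ be the measure in \eqref{pred} for the $k$-th predictor, and let $Q=Q_k\otimes Q_{k-1}$. Then $\E_QW\le4\eta_{k-1}^2$. By Jensen's inequality,
$$\E_Q\big[\beta|X|-\beta^2W/2\big]\le R_{k-1}+R_k+\log(2Z_k)\le T+1+Y_U.$$
Consequently
$$\Big|\E_{Q_k}\sum_jv_j^kg_j-\E_{Q_{k-1}}\sum_jv_j^{k-1}g_j\Big|\le\E_Q|X|\le\eta_{k-1}\sqrt T\,(4+Y_U).$$
Also $\E_{Q_k}|\sum_j(v^k_j-\la_j)g_j|\le(\#J)^{1/2}\eta_k$, which tends to $0$. Summing over $k$ gives \eqref{local}.

We pass to $L^p$ by a stopping time decomposition. Let $f$ be real, with $D_jf=0$ for $j\notin J$. On each cube of generation $j-1$ let $b_j$ be the maximum of $|D_jf|$ there. Put
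$$S_j=\Big(\sum_{i\le j}b_i^2\Big)^{1/2},\qquad S=\sup_jS_j.$$
Since $b_j\le2^nE_{j-1}|D_jf|$, the inequalities of Stein and Burkholder give $\|S\|_p\le C\|f\|_p$. Write
$$f=\sum_{t\in\Z}f_t,\qquad f_t=\sum_j1_{\{2^t<S_j\le2^{t+1}\}}D_jf.$$
The set $\{S>2^t\}$ is the union of a collection $\mathcal G_t$ of disjoint dyadic cubes: at each of its points take the cube of generation $j-1$, where $j$ is the first index with $S_j>2^t$. The function $f_t$ vanishes outside these cubes. On each of them \eqref{local} applies to the differences of $2^{-t-1}f_t$, with
$$a_j=2^{-t-1}b_j1_{\{2^t<S_j\le2^{t+1}\}}.$$
Hence
$$H_\La f\le B\sum_t2^{t+1}\sum_{U\in\mathcal G_t}(4+Y_U)1_U.$$
Let $h\ge0$ and $1<r<p'$, and let $h^*$ be the $r$-th root of the dyadic maximal function of $h^r$. H\"older's inequality and \eqref{local} give $\int_U(4+Y_U)h\le C\int_Uh^*$. Therefore
$$\int(H_\La f)\,h\le CB\sum_t2^t\int_{\{S>2^t\}}h^*\le CB\int Sh^*\le CB\|f\|_p\|h\|_{p'}.$$
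The proposition follows by duality.
\end{proof}

Apply Proposition 2 with $\eta_k=2\rho^k$ and the costs of Lemma 1. Since $\sqrt{R_k}\le\sum_{l<k}\sqrt{3(k-l)d_l}$, we get $B\le C(1+\sum_l\rho^l\sqrt{d_l})$. So for sequences with values in $[0,1]$,
\begin{equation}\label{dudley}
\|H_\La\|\le C_{p,n}\Big(1+\int_0^1\sqrt{d(\La,\e)}\,d\e\Big).
\end{equation}

\section{Families inducing bounded maximal Fourier multipliers}

The passage from martingales to multipliers rests on almost orthogonality, as in [G-H-S]. Part (ii) of the next lemma is the one-parameter strong type case of [K-K-L, Theorem 1.1], and we follow the scheme of its proof. We include the argument because we also need (i) on $\R^n$.

\begin{lemma}
(i) Let $\phi$ be smooth and supported in $\{1/4\le|\xi|\le4\}\subset\R^n$, and let $P_j$ have the symbol $\phi(2^{-j}\xi)$. Then
$$\Big\|\sup_{\la\in\La}\Big|\sum_j\la_jP_jg_j\Big|\Big\|_p
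\le C\|\phi\|_{C^{n+1}}\|H_\La\|\,\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_p.$$

(ii) For $n=1$ we have $c_p\|H_\La\|\le\|M_\La\|\le C_p\|H_\La\|$.
\end{lemma}

\begin{proof}
Let $\|\phi\|_{C^{n+1}}=1$. The kernel of $P_0$ has mean zero and is bounded by $C(1+|x|)^{-n-1}$. We show that for some $c=c(p)>0$ and all $h\in\Z$,
\begin{equation}\label{ao}
\Big\|\sum_jD_{j+h}P_jg_j\Big\|_p\le C2^{-c|h|}\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_p.
\end{equation}
With $c=0$ this holds for every $p$, by the inequalities of Burkholder and Fefferman--Stein. By interpolation, orthogonality and scaling, it then suffices to show that $D_hP_0$ has norm at most $C2^{-|h|/2}$ on $L^2$.

For $h\ge0$ this follows from Poincar\'e's inequality. For $h<0$ we pass to the adjoint. A function $g$ which is constant on cubes of side $2^{|h|}$ satisfies
$$\|g(\cdot-y)-g\|_2\le C(2^{-|h|}|y|)^{1/2}\|g\|_2.$$
Integrating against the kernel gives $\|P_0g\|_2\le C2^{-|h|/2}\|g\|_2$. This proves \eqref{ao}.

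Let $G_h$ be the sum on the left of \eqref{ao}. Then
$$\sum_j\la_jP_jg_j=\sum_h\sum_i\la_{i-h}D_iG_h.$$
Now (i) follows from \eqref{ao} and the shift invariance of $\|H_\La\|$.

Take $\phi=1$ on $\{1\le|\xi|\le2\}$ and $g_j=\Delta_jf$. Then (i) and the Littlewood--Paley inequality give the upper bound in (ii). With the same choice, \eqref{ao} and duality show that $B_h=\sum_j\Delta_{j+h}D_j$ has norm at most $C2^{-c|h|}$ on $L^p$. The lower bound in (ii) follows from the identity
$$\sum_j\la_jD_jf=\sum_h\sum_i\la_{i-h}\Delta_iB_hf$$
and the shift invariance of $\|M_\La\|$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $\La$ consist of the indicator functions of the members of $\cF$. By Proposition 1 with $\e=1/2$, by \eqref{dudley} and by Lemma 2 (ii),
$$c_p\sqrt{d(\cF)}\le\|M_\cF\|\le C_p\big(1+\sqrt{d(\cF)}\big).$$
Since $\cF$ contains a nonempty set, we also have $\|M_\cF\|\ge1$. This gives the norm estimate, and with it the equivalences.
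\end{proof}

For general symbols we need a trigonometric substitute for \eqref{test}. Consider a tree of depth $D$ whose labels are positive and increase by at least $G$ along each edge. Let $w^+$ be the Fej\'er mean of order $K$ of the indicator function of $\{\cos y>0\}$, and let $w^-=1-w^+$. Put
\begin{equation}\label{poly}
w_u(y)=\prod_{i<|u|}w^{u_{i+1}}\big(2^{j(u|i)}y\big),\qquad
F_\la(y)=\sum_{|u|<D}\la_{j(u)}w_u(y)e^{\mathrm i2^{j(u)}y}.
\end{equation}
Write $F$ for $F_\la$ when $\la\equiv1$. Norms on the circle refer to normalized measure.

\begin{lemma}
Suppose that $\La$ has values in $[0,1]$ and shatters this tree with margin $\e$. Let $K\ge(C_0D/\e)^2$, where $C_0$ is a large absolute constant, and let $2^G\ge100K$. Then
$$\|F\|_p\le C_p\sqrt D,\qquad \sup_{\la\in\La}|F_\la|\le D,\qquad\Big\|\sup_{\la\in\La}|F_\la|\Big\|_1\ge\e D/2.$$
\end{lemma}

\begin{proof}
We have $w_u\ge0$ and $\sum_{|u|=i}w_u=1$ for each $i$, which gives the second inequality. Moreover,
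\begin{equation}\label{deg}
\deg w_u\le2K2^{j(u)-G}\le2^{j(u)}/50.
\end{equation}
Words with the same label are incomparable. So $W_j=\sum_{j(u)=j}w_u$ satisfies $W_j\le1$, and $\sum_jW_j^2\le D$. The first inequality follows from \eqref{deg} and the Littlewood--Paley inequality on the circle.

Define a branch $\theta(y)$ by $\theta_{i+1}=\operatorname{sign}\cos y_i$, where $y_i=2^{j(\theta|i)}y$. Since $G\ge2$, the set $\{\theta|i=u\}$ is a union of full periods of $\cos(2^{j(u)}y)$. Hence $y_i$ is uniformly distributed modulo $2\pi$, conditionally on $\theta|i$. The $L^1$ distance from $w^+$ to the indicator function of $\{\cos y>0\}$ is at most $CK^{-1/2}$. It follows that
$$\|1-w_{\theta|i}\|_1\le CDK^{-1/2}.$$
Choose $\la$ for the branch $\theta(y)$ according to \eqref{margin}. Then
$$\operatorname{Re}F_\la(y)\ge\sum_{i<D}\big(\e|\cos y_i|+s(\theta|i)\cos y_i\big)-2\sum_{i<D}\big(1-w_{\theta|i}(y)\big).$$
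The mean of the right side is at least $(2/\pi)\e D-CD^2K^{-1/2}$, which is at least $\e D/2$.
\end{proof}

Large gaps between the labels can always be arranged. A shattered tree of depth $DG$ contains a shattered tree of depth $D$ whose labels increase by at least $G$ along each edge: after every letter insert $G-1$ letters $+$.

\begin{proof}[Proof of Theorem 2]
(i) We may assume that $q\ge1$. Let $\sum_j\psi(2^{-j}\xi)=1$, where $\psi$ is smooth, $0\le\psi\le1$, and $\psi$ is supported in $\{1/2\le|\xi|\le2\}$. Let $\phi$ be smooth, equal to $1$ on this annulus and supported in $\{1/4\le|\xi|\le3\}$. Expanding in a Fourier series on $[-\pi,\pi]^n$ gives
$$m(2^j\xi)\psi(\xi)=\sum_{\nu\in\Z^n}c_\nu(m,j)\,e^{\mathrm i\nu\cdot\xi}\phi(\xi)^2.$$
By \eqref{mikhlin}, $|c_\nu(m,j)|\le C_N(1+|\nu|)^{-N}$ for every $N$.

Let $\La_\nu$ be the family of real parts, or the family of imaginary parts, of the sequences $c_\nu(m,\cdot)$, $m\in\cM$. We apply Lemma 2 (i) with the symbol $e^{\mathrm i\nu\cdot\xi}\phi(\xi)$ and with $\hat g_j=\phi(2^{-j}\cdot)\hat f$. It shows that it is enough to prove
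\begin{equation}\label{nu}
\|H_{\La_\nu}\|\le C(1+|\nu|)^{-2n-2}.
\end{equation}

Let $N>n$, and let $L>2|\nu|$ be an integer. The Riemann sum for $c_\nu(m,j)$ on the grid of mesh $2\pi/L$ equals $\sum_{\mu\in\Z^n}c_{\nu+L\mu}(m,j)$. So it differs from $c_\nu(m,j)$ by at most $CL^{-N}$. This Riemann sum is a linear combination of the values $m(2^j\xi)$ at no more than $L^n$ points $\xi\neq0$. Its coefficients do not depend on $m$ or $j$, and their absolute values add up to at most $1$.

By Lemma 1, each $\La^\xi$ has a predictor with error $L^{-N}$ and cost $CL^{Nq}$. Run these predictors independently and form the real or imaginary part of the same combination. Taking the product of the measures $Q$, we obtain a predictor for $\La_\nu$ with error $CL^{-N}$ and cost $CL^{n+Nq}$.

Use this for $L=2^{k+1}\lceil1+|\nu|\rceil$, $k\ge1$, and take $\eta_0=C(1+|\nu|)^{-N}$. For large $N$, Proposition 2 gives
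$$\|H_{\La_\nu}\|\le C(1+|\nu|)^{n/2-N(1-q/2)}.$$
As $q<2$, this implies \eqref{nu} when $N$ is large enough.

(ii) Let $A=\|M_\cM\|$. Suppose that some $\La^\xi$ shatters with margin $\e$ a tree of depth $D$ with gaps $G$, where $K$ and $G$ are as in Lemma 3. After multiplying $\xi$ by a power of $2$ we may assume that the labels are positive. Let $T_m$ be the multiplier $(m(k\xi))_{k\ge1}$ on the circle. Then
\begin{equation}\label{deleeuw}
\Big\|\sup_{m\in\cM}|T_mF|\Big\|_p\le A\|F\|_p.
\end{equation}
This is de Leeuw's argument: apply the maximal inequality for a finite subfamily to $F(\xi\cdot x)\chi(\delta x)$, where $\chi\ne0$ is a Schwartz function, and let $\delta\to0$.

We compare $T_mF$ with $F_\la$, where $\la_j=m(2^j\xi)$. By \eqref{mikhlin} we can write
$$m(2^j(1+\tau)\xi)-m(2^j\xi)=\tau\,b(\tau),\qquad|\tau|\le1/4,$$
where $b$ is supported in $[-1/2,1/2]$ and its $C^2$ norm is bounded independently of $m$, $j$ and $\xi$. Thus $|\hat b(z)|\le C(1+z^2)^{-1}$. In view of \eqref{deg},
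$$\sup_m|T_mF(y)-F_\la(y)|\le C\sum_u2^{-j(u)}\int_\R\big|w_u'(y+2^{-j(u)}z)\big|\frac{dz}{1+z^2}.$$
By \eqref{deg} and Bernstein's inequality, the $L^1$ norm of the right side is at most
$$CK2^{-G}\sum_u\|w_u\|_1=CK2^{-G}D.$$
Choose $K=\lceil(C_0D/\e)^2\rceil$. Then choose $G\le C\log(2D/\e)$ so that $2^G\ge100K$ and the last quantity is at most $\e D/4$. Lemma 3 and \eqref{deleeuw} give $\e D/4\le C_pA\sqrt D$.

This is false for $D=\lfloor(4C_pA/\e)^2\rfloor+1$. For this $D$, therefore, no $\La^\xi$ shatters a tree of depth $DG$ with margin $\e$. Hence $d(\cM,\e)<DG\le C\e^{-2}\log(2/\e)$.
\end{proof}

\section{Examples}

For $E\subset\Z$ let $\cF_E=\{E-k:k\in\Z\}$. Then $M_{\cF_E}$ is the maximal operator of the dyadic dilates of one symbol, that of $\sum_{j\in E}\Delta_j$.

If $E=\{j\le0\}$, then $d(\cF_E)=1$, since a translate which omits the label of the root omits all later labels. This is the classical inequality for lacunary partial sums. Without the requirement that the labels increase, this family would shatter trees of every depth.

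Suppose that every nonzero integer has at most one representation as a difference of two elements of $E$. Two distinct labels then lie in at most one translate, so $d(\cF_E)\le2$. The maximal operator is therefore bounded. For infinite $E$, such as $\{2^i:i\ge0\}$, the sequence $1_E$ neither decays nor has bounded variation.

If $E=\bigcup_{i\ge1}[4^i,2\cdot4^i)$, then $d(\cF_E)=\infty$. Indeed, for $0\le k,c\le L$ and all large $i$, the integer $4^i-c$ belongs to $E-k$ exactly when $k\ge c$. So a binary search for $k$ can be carried out with increasing labels.

Let $\alpha$ be irrational and $E=\{j:j\alpha\in[0,1/2)\bmod1\}$. Again $d(\cF_E)=\infty$. Given an open arc of length less than $1/2$, choose an arbitrarily large $j$ with $-j\alpha$ in the arc. The condition $j\in E-k$ splits the arc of possible values of $k\alpha$ into two arcs, and we repeat the step in each of them. All the resulting arcs contain points $k\alpha$. So the maximal operator is unbounded, although the translates form at most $2N$ patterns on any $N$ integers.

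Finally we consider the critical case of Theorem 2, with $n=1$. Let $0\le\psi\le1$ be smooth, supported in $\{1<|\xi|<2\}$ and equal to $1$ for $1.4\le|\xi|\le1.6$. To a family $\La$ associate the family $\cM$ of symbols $\sum_j\la_j\psi(2^{-j}\xi)$. It satisfies \eqref{mikhlin}, and $d(\cM,\e)=d(\La,\e)$. Among the nonnegative rational sequences with finite support in $\{1,2,\dots\}$, let
$$\La_1=\Big\{\la:\sum_j\la_j^2\le1\Big\},\qquad\La_2=\{\la:\la_j\le j^{-1/2}\text{ for all }j\ge1\}.$$
For both families $d(\La_i,\e)$ is comparable to $\e^{-2}$ as $\e\to0$. The lower bounds come from varying $c\e^{-2}$ coordinates independently. The upper bound for $\La_2$ holds because every label must satisfy $j^{-1/2}\ge2\e$. For $\La_1$ it follows from Proposition 1, since $H_{\La_1}$ is dominated by the martingale square function.

The maximal operator of the first family of symbols is dominated by a Littlewood--Paley square function, so it is bounded. For the second, fix a Schwartz function $\chi\ne0$ with spectrum in $[-1/10,1/10]$ and put
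$$f(x)=\chi(x)\sum_{j=1}^Nj^{-1/2}\cos(3\cdot2^{j-1}x).$$
Then $\|f\|_p\le C\sqrt{\log N}$. The maximal function is at least
$$|\chi(x)|\sum_{j=1}^Nj^{-1}\big(\cos(3\cdot2^{j-1}x)\big)^+,$$
whose norm is at least $c\log N$. So the second operator is unbounded.

\section{Rearrangements of Littlewood--Paley series}

Let $\pi$ be a permutation of $\N=\{1,2,\dots\}$. We call a tree with labels in $\N$ a {\it search tree for} $\pi$ if, for every word $u$, the list $\pi(1),\pi(2),\dots$ shows the labels of the words beginning with $u-$ before $j(u)$, and the labels of the words beginning with $u+$ after $j(u)$.

\begin{theor}
For a permutation $\pi$ and $1<p<\infty$ the following are equivalent.

(i) The series $\sum_k\Delta_{\pi(k)}f$ converges almost everywhere for every $f\in L^p(\R)$.

(ii) The series $\sum_kD_{\pi(k)}f$ converges almost everywhere for every $f\in L^p[0,1]$.

(iii) The search trees for $\pi$ have bounded depth.
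\end{theor}

\begin{proof}
Let $\cF$ consist of the sets $\{\pi(1),\dots,\pi(N)\}$, $N\ge0$. Condition \eqref{sets} says that $N\ge\pi^{-1}(j(\theta|i))$ exactly when $\theta_{i+1}=+$. Hence $\cF$ shatters a tree if and only if it is a search tree for $\pi$.

Assume (iii). By Theorem 1 and \eqref{dudley}, the maximal partial sum operators of both series are bounded on $L^p$. For a dense set of $f$ the series are finite sums. This gives (i) and (ii).

Assume that (iii) fails. By passing to subtrees we find search trees of any depth, with arbitrarily large labels and arbitrarily large gaps. Choose successively trees of depth $16^r$, $r\ge1$, to which Lemma 3 applies with $\e=1/2$. Arrange that in the list $\pi(1),\pi(2),\dots$ all labels of one tree come before all labels of the next.

Let $f_r$ be the function \eqref{test} for the $r$-th tree, with $I=[0,1)$. Let $F_r$ be the polynomial $F$ of \eqref{poly} for the same tree. With $\chi$ as in Section 5, put
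$$f=\sum_r8^{-r}f_r,\qquad g(x)=\chi(x)\sum_r8^{-r}F_r(3x/2).$$
The norms of $f_r$ and $F_r$ are at most $C_p4^r$, so $f$ and $g$ belong to every $L^p$.

Some partial sum of the rearranged martingale series of $f_r$ equals the number of letters $+$ in $\theta(x)$. This number is at least $16^r/2$ on a set of measure at least $1/2$.

By \eqref{deg}, the terms of $\chi(x)F_r(3x/2)$ with label $j$ have their spectrum in $(2^j,2^{j+1}]$. So the rearranged partial sums of this function are $\chi(x)F_\la(3x/2)$, where $F_\la$ is formed from the $r$-th tree and $\la$ runs through the indicator functions of the members of $\cF$. By Lemma 3, $\sup_\la|F_\la|\ge16^r/8$ on at least one eighth of the circle.

In each case a set of positive measure lies in infinitely many of these sets. Also $\chi\ne0$ almost everywhere, since $\chi$ is analytic. The trees occupy disjoint stretches of the rearranged series, and $8^{-r}16^r\to\infty$. Therefore the series in (ii) for $f$ and the series in (i) for $g$ both violate Cauchy's criterion on sets of positive measure.
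\end{proof}

\section*{References}

[A-Y] N. Alon, O. Ben-Eliezer, Y. Dagan, S. Moran, M. Naor, E. Yogev, Adversarial laws of large numbers and optimal regret in online classification, Proc. 53rd ACM Symposium on Theory of Computing (2021).

[B-P-S] S. Ben-David, D. P\'al, S. Shalev-Shwartz, Agnostic online learning, Proc. 22nd Conference on Learning Theory (2009).

[B-D-R] A. Block, Y. Dagan, A. Rakhlin, Majorizing measures, sequential complexities, and online learning, Proc. 34th Conference on Learning Theory (2021).

[C-G-H-S] M. Christ, L. Grafakos, P. Honz\'\i k, A. Seeger, Maximal functions associated with Fourier multipliers of Mikhlin--H\"ormander type, Math. Z. {\bf 249} (2005), 223--240.

[D-T] H. Dappa, W. Trebels, On maximal functions generated by Fourier multipliers, Ark. Mat. {\bf 23} (1985), 241--259.

[G-H-S] L. Grafakos, P. Honz\'\i k, A. Seeger, On maximal functions for Mikhlin--H\"ormander multipliers, Adv. Math. {\bf 204} (2006), 363--378.

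[K-K-L] A. Kamont, G. A. Karagulyan, M. T. Lacey, On maximal Fourier multipliers over dyadic blocks, arXiv:2612.22207 (2026).

[K-S] B. S. Kashin, A. A. Saakyan, Orthogonal Series, Transl. Math. Monographs {\bf 75}, Amer. Math. Soc., 1989.

[L] N. Littlestone, Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm, Machine Learning {\bf 2} (1988), 285--318.

[R-S-T] A. Rakhlin, K. Sridharan, A. Tewari, Sequential complexities and uniform martingale laws of large numbers, Probab. Theory Related Fields {\bf 161} (2015), 111--153.

\end{document}
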